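\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}

\title[The slow bond problem and Hecke algebras]{The slow bond problem for ASEP and random walks on Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the asymmetric simple exclusion process (ASEP) on $\Z$ with an arbitrary asymmetry $0<q<1$, in which the rates of finitely many bonds are changed by at most $\varepsilon$. We prove that the maximal current drops by at most $e^{-c/\varepsilon}$. This is the order that Costin, Lebowitz, Speer and Troiani predicted for a slow bond in the totally asymmetric case. The process has no last passage percolation representation, and the proof relies instead on its structure as a random walk on a Hecke algebra.
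\end{abstract}

\maketitle

\section{Introduction}

The question of how much a single slow bond lowers the current of an exclusion process was raised by Janowsky and Lebowitz \cite{JL}. For the totally asymmetric process (TASEP) with one bond of rate $1-\varepsilon$, simulations suggested that there is no loss for small $\varepsilon$ \cite{HTN}, while series expansions pointed to a loss of order $e^{-c/\varepsilon}$ \cite{CLST}. Basu, Sidoravicius and Sly \cite{BSS} proved that the loss is positive. Sarkar, Sly and Zhang \cite{SSZ} proved that it is smaller than any power of $\varepsilon$, and left the order $e^{-c/\varepsilon}$ as an open problem. Both proofs study geodesics in last passage percolation. When particles can also jump backwards, with rate $q>0$, there are no geodesics, and we know of no analog of \cite{SSZ}. Here we show that for every $0<q<1$ the maximal current $J$ in the presence of a slow bond, or of any local change of the rates by at most $\varepsilon$, satisfies
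$$
J\ \ge\ \frac{1-q}{4}-e^{-c/\varepsilon}
$$
(Theorem \ref{th:main}). The number $(1-q)/4$ is the maximal current without the defect.

Our starting point is the proposal of Bufetov \cite{Buf} to treat particle systems as random walks on Hecke algebras, and to regard the algebra itself as the source of their integrability. A defect destroys the known exact formulas for ASEP, but the process remains such a random walk. We use the algebra in three ways.

First, for arbitrary rates, the expected current is a supermodular function of the initial height profile and satisfies a Harnack inequality (Theorem \ref{th:pos}). This comes from the positivity of the action of the generators on link patterns, and it replaces the convexity of last passage times.

Second, the braid relation gives an exact lattice version of Galilean invariance for the homogeneous process (Proposition \ref{prop:boost}). It shows that the response to a suitable local perturbation carries an explicit factor $1/t$.

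Third, the type-position symmetry of \cite{BB}, \cite{Buf} has a version for arbitrary initial conditions (Proposition \ref{prop:dual}). It lets us control the density at a single site using only one-point estimates for the step initial condition (Section \ref{sec:3}).

These tools are combined as follows. The loss of current is at most $\varepsilon\kappa$, where $\kappa$ is the mean sensitivity of the current to one jump across the defect. We prove that, in the long time limit and for every $T\ge2$,
$$
\kappa\ \le\ CT^{-1/2}\log T+C\varepsilon\,\kappa\log T ,
$$
and we take $\log T$ to be a small multiple of $1/\varepsilon$. The same mechanism makes the binding energy of a weak potential in two dimensions exponentially small \cite{Sim}.

The paper concerns the upper bound on the loss only. We do not prove a matching lower bound, and our constants degenerate as $q\to0$, so TASEP itself is not covered.

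\section{ASEP as a random walk on a Hecke algebra}
\label{sec:2}

\subsection{Inhomogeneous rates}

We fix $q\in(0,1)$. The letters $C,c$ denote positive constants that depend only on $q$ and on the parameters $d$, $D$ introduced below. A configuration is $\eta\in\{0,1\}^{\Z}$, and the bond $y$ joins the sites $y$ and $y+1$. Given a bond $y$, let $f^{10}$ and $f^{01}$ be the values of a function $f$ after the pair $(\eta(y),\eta(y+1))$ is overwritten by $10$ and by $01$. Set
$$
\nabla_y f:=f^{01}-f^{10},\qquad L_yf:=j_y\nabla_yf,
$$
$$
j_y:=\eta(y)(1-\eta(y+1))-q\,\eta(y+1)(1-\eta(y)).
$$
The operators $1+L_y$ satisfy the relations of the Hecke algebra of type A, see \cite{ADHR}, \cite{Buf}. In terms of $L_y$, these relations say that $L_y$ and $L_z$ commute for $|y-z|\ge2$, and that
\begin{equation}
\label{eq:hecke}
L_y^2=-(1+q)L_y,\qquad L_yL_{y+1}L_y-qL_y=L_{y+1}L_yL_{y+1}-qL_{y+1}.
\end{equation}
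Applying $1+L_y$ with rate $r_y\in[0,2]$ gives the ASEP with generator $L^r=\sum_y r_yL_y$ and semigroup $P^r_t$. A particle crosses the bond $y$ with rate $r_y$ to the right and with rate $qr_y$ to the left. For $r\equiv1$ we write $L$ and $P_t$.

A \emph{height function} of $\eta$ is a map $h:\Z\to\Z$ with $h(y-1)-h(y)=\eta(y)$. A jump to the right across the bond $y$ raises $h(y)$ by one. Thus $\nabla_yh(x)=\mathbf 1_{x=y}$, and $h_t(y)-h_0(y)$ is the total current through $y$. Let $\nu$ be the Bernoulli product measure of density $1/2$, and write $\av f=\int f\,d\nu$. We use three standard facts, see \cite{Lig} and \cite[Section 2]{ACG}.
\begin{enumerate}
\item[(a)] The graphical construction preserves the orders $\eta\le\eta'$ and $h\le h'$, and commutes with adding constants to $h$.
\item[(b)] There is $C_0\ge1$ with the following property. If $R\ge C_0t$ and two initial height functions agree on $[x-R,x+R]$, then their evolutions agree at $x-1$ and $x$ up to time $t$, with probability at least $1-Ce^{-R}$.
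\item[(c)] The measure $\nu$ is stationary for $P_t$, and the adjoint $P_t^*$ in $L^2(\nu)$ is the mirror image of $P_t$.
\end{enumerate}
Our operators act on functions $\varphi(\eta)$ and $h(x)+\varphi(\eta)$, where the dependence of $\varphi$ on $\eta(y)$ decays exponentially in $|y|$. By (b), the semigroups preserve this class, the series of operators below converge absolutely on it, and the process on $\Z$ is the limit of the processes on finite segments with closed ends.

\subsection{The boost operator}

Set
$$
B:=\sum_y yL_y,\qquad Q:=\sum_y[L_y,L_{y+1}].
$$
The operator $B$ is the boost operator of integrable spin chains \cite{Tet}. A commutation relation of a similar kind for TASEP underlies \cite{PS}. Let $\theta$ be the function of $(\eta(-1),\eta(0),\eta(1))$ that equals
$$
1\text{ on }100,\,110;\qquad -(1+q)\text{ on }010,\,101;\qquad q\text{ on }001,\,011;\qquad 0\text{ on }000,\,111 .
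$$

\begin{proposition}
\label{prop:boost}
We have
$$
tP_tQ=P_tB-BP_t,\qquad (1-q)\,\theta=L(j_{-1}+j_0)-Q\eta(0).
$$
\end{proposition}

\begin{proof}
Only neighboring generators fail to commute, so $LB-BL=Q$. We claim that $[L,Q]=0$. For $a=L_y$ and $b=L_{y+1}$, relations \eqref{eq:hecke} give $[a+b,[a,b]]=2(bab-aba)=2q(b-a)$, and these terms telescope. The other terms cancel in pairs, because the Jacobi identity gives $[L_{y-1},[L_y,L_{y+1}]]+[L_{y+1},[L_{y-1},L_y]]=0$. Hence $\frac{d}{du}P_uBP_{t-u}=P_uQP_{t-u}=P_tQ$, which proves the first identity.

Next, $Qh(y)=(L_{y-1}-L_{y+1})j_y$ and $\eta(0)=h(-1)-h(0)$. Therefore
$$
L(j_{-1}+j_0)-Q\eta(0)=2L_0j_{-1}+2L_{-1}j_0-(1+q)(j_{-1}+j_0).
$$
Since $L_0j_{-1}=j_0\,(q+(1-q)\eta(-1))$ and $L_{-1}j_0=j_{-1}(1-(1-q)\eta(1))$, the right-hand side is $(1-q)\bigl[j_{-1}(1-2\eta(1))-j_0(1-2\eta(-1))\bigr]=(1-q)\theta$.
\end{proof}

\subsection{Positivity}

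The next theorem holds for arbitrary rates. Its proof uses link patterns, which are familiar from the Temperley--Lieb quotient of the Hecke algebra and from the graphical calculus of \cite{FK}.

\begin{theorem}
\label{th:pos}
Let $\Phi=P^r_th(0)$. Then $0\le\nabla_y\Phi\le1$ for all $y$, and $\nabla_y\nabla_z\Phi\ge0$ for $|y-z|\ge2$. Moreover,
\begin{equation}
\label{eq:harnack}
\nabla_y\Phi\big|_{\eta(y-1)=0,\ \eta(y+2)=1}\ \ge\ q\,\nabla_y\Phi\big|_{\eta(y-1)=1,\ \eta(y+2)=0}.
\end{equation}
\end{theorem}

\begin{proof}
The first claim follows from (a). For the other two we work on a finite segment, where $h(0)=\sum_{x>0}\eta(x)$.

A \emph{pattern} consists of non-crossing arcs that match some of the sites, with no unmatched site below an arc, together with a value $0$ or $1$ at each unmatched site. We write $\ket{\cdot}$ for a point mass. To an arc $(a,b)$ that encloses $n$ other arcs we attach the signed measure
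$$
e_n(a,b):=\ket{0_a1_b}-q^n\ket{1_a0_b}.
$$
The measure of a pattern is the tensor product of these factors and of the point masses at the unmatched sites.

Let $e=e_0(y,y+1)$. Acting on measures, $L_y$ sends $\ket{1_y0_{y+1}}$ to $e$, sends $\ket{0_y1_{y+1}}$ to $-qe$, and kills the other two states. If $y$ and $y+1$ are both unmatched, this is a Markov move between patterns with the same arcs. Otherwise, expanding the factors that contain $y$ and $y+1$, we find
\begin{align*}
e&\mapsto-(1+q)\,e,\\
e_n(a,y)\,\ket{0_{y+1}}&\mapsto\ket{0_a}\,e,\\
e_n(a,y)\,\ket{1_{y+1}}&\mapsto q^{n+1}\ket{1_a}\,e,\\
e_n(a,y)\,e_m(y+1,b)&\mapsto e_{n+m+1}(a,b)\,e,\\
e_{n+m+1}(a,y+1)\,e_m(b,y)&\mapsto q^{m+1}e_n(a,b)\,e\qquad(a<b<y).
\end{align*}
The remaining cases follow by reflecting the segment and exchanging $0$ with $1$, which preserves the dynamics and each $e_n$. In every line the right-hand side again belongs to a pattern, and every arc carries the correct index.

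Thus $L^r$ acts on the list of patterns with at least one arc by a matrix with nonnegative off-diagonal entries. Consequently, $P^r_t$ sends the measure of such a pattern to a nonnegative combination of such measures.

It remains to integrate the linear function $h(0)$ against them. An innermost arc has total mass zero, so the integral vanishes if there are two innermost arcs. If $(y,y+1)$ is the only innermost arc, the integral is $\mathbf 1_{y=0}\prod(1-q^n)\ge0$, with the product taken over the other arcs. Hence $\Phi$ has a nonnegative integral against every pattern with at least one arc. The two arcs $(y,y+1)$, $(z,z+1)$ give $\nabla_y\nabla_z\Phi\ge0$. The nested arcs $(y-1,y+2)$, $(y,y+1)$ give \eqref{eq:harnack}.
\end{proof}

Let $\sigma_x$ be the mirror image of $\theta$, centered at $x$. That is, $\sigma_x$ is $\theta$ evaluated at $(\eta(x+1),\eta(x),\eta(x-1))$. For a function $\Phi=h(z)+\varphi(\eta)$, let $\Delta_y(\alpha,\beta)$ be the $\nu$-average of $\nabla_y\Phi$ given $\eta(y-1)=\alpha$ and $\eta(y+2)=\beta$. We normalize $h$ to vanish at any point other than $x-1$ and $x$. Summing over the three sites gives
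\begin{equation}
\label{eq:pairing}
16\av{\sigma_x\Phi}=a_x+b_{x-1},
\end{equation}
where
$$
a_y:=\sum_{\beta}\bigl(\Delta_y(0,\beta)-q\Delta_y(1,\beta)\bigr),\qquad b_y:=\sum_{\alpha}\bigl(\Delta_y(\alpha,1)-q\Delta_y(\alpha,0)\bigr).
$$
In particular, $\av{\sigma_x\Phi}$ does not depend on the normalization of $h$.

\begin{corollary}
\label{cor:source}
If $\Phi$ is an average over $t$ of the functions $P^r_th(0)$, then
$$
\av{(\sigma_x+\sigma_{x+1})\Phi}\ \ge\ \tfrac18\,q(1-q)\av{\nabla_x\Phi}.
$$
\end{corollary}

\begin{proof}
Fix $y$ and condition on $\eta(y-1)$. For $z\ge y+2$, let $p_z$ be the change of the average of $\nabla_y\Phi$ when $\eta(z)$ is switched from $0$ to $1$. Then $p_{z+1}-p_z$ is the average of $\nabla_z\nabla_y\Phi\ge0$, and $p_z\to0$ as $z\to\infty$. So $p_{y+2}\le0$, which means $\Delta_y(\alpha,1)\le\Delta_y(\alpha,0)$. In the same way, $\Delta_y(0,\beta)\le\Delta_y(1,\beta)$.

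By \eqref{eq:harnack}, all four numbers $\Delta_y(\alpha,\beta)$ therefore lie between $q\Delta_y(1,0)$ and $\Delta_y(1,0)$. It follows that $a_y\ge0$, $b_y\ge0$, and
\begin{align*}
a_y+b_y&=2\bigl(\Delta_y(0,1)-q\Delta_y(1,0)\bigr)+(1-q)\bigl(\Delta_y(0,0)+\Delta_y(1,1)\bigr)\\
&\ge2q(1-q)\av{\nabla_y\Phi}.
\end{align*}
Now apply \eqref{eq:pairing} at $x$ and at $x+1$.
\end{proof}

\subsection{Duality}

Let $\Gamma:\Z\to\Z$ be a path with increments in $\{-1,0,1\}$, and let $R$ be a positive integer. Define a Markov chain $(m_y)_{-R\le y\le R}$ with $m_{-R}=\Gamma(-R)$ as follows. If $\Gamma(y)=\Gamma(y-1)-1$, then
$$
m_y=m_{y-1}-1\quad\text{with probability}\quad q^{\Gamma(y-1)-m_{y-1}}.
$$
In all other cases $m_y=m_{y-1}$. The chain is non-increasing and satisfies $m_y\le\Gamma(y)$. Put $K_R(\Gamma):=\E m_R$. If $\Gamma$ is non-increasing near $-\infty$ and non-decreasing near $+\infty$, then $K_R(\Gamma)$ is constant for large $R$, and we denote this value by $K(\Gamma)$. The difference $\Gamma-m$ is a queue of the type used in \cite{Mar}, and its transition matrices represent the algebra of \cite{DEHP}.

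Let $\zeta^x_t$ be the homogeneous ASEP started with particles at all sites $\le x$ and holes elsewhere. Let $H^x_t(y)$ be its number of holes at sites $\le y$. The next statement reverses the order in which the generators act, as does the anti-involution of \cite[Proposition 2.1]{Buf}. For $q=0$ one has $K=\min$, and it reduces to the variational formula of \cite{Sep}.

\begin{proposition}
\label{prop:dual}
For every initial height function $h$ we have $P_th(x)=\E\,K(h+H^x_t)$.
\end{proposition}

\begin{proof}
Work on the sites $-R<y\le R$. For a configuration $\zeta$ with hole count $H$, let $\Gamma=h+H$. The increment of $\Gamma$ at $y$ is $1-\eta(y)-\zeta(y)$. If $\zeta$ is the step at $x$, then $K_R(\Gamma)=h(x)$. So it suffices to check that $L_y$ acts on $K_R(\Gamma)$ in the same way through $h$ and through $\zeta$. Either action changes only the value $\Gamma(y)$.

If $\Gamma(y-1)\ne\Gamma(y+1)$, then $K_R$ does not depend on $\Gamma(y)$. Suppose that $\Gamma(y-1)=\Gamma(y+1)=g$, and let $K_-,K_0,K_+$ be the values of $K_R$ for $\Gamma(y)=g-1,g,g+1$. In these three cases the chain goes down during the two steps with probabilities $p$, $0$, $qp$, where $p=q^{g-m_{y-1}}$. Hence
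\begin{equation}
\label{eq:dehp}
K_+-K_0=q(K_--K_0).
\end{equation}
If $\eta$ and $\zeta$ coincide on the bond, or if both are constant on it, the two actions agree trivially. Otherwise one of them is $10$ and the other is $01$, and the two actions are the two sides of \eqref{eq:dehp}.
\end{proof}

\begin{lemma}
\label{lem:K}
\emph{(i)} If $\Gamma$ and $\Gamma'=\Gamma-\mathbf 1_{[X,\infty)}$ are both paths as above, then $0\le K_R(\Gamma)-K_R(\Gamma')\le1$. The difference equals $\mathbf 1_{X<0}$ when $|X|>R$.

\emph{(ii)} For every $y_*$ with $|y_*|\le R$,
$$
|K(\Gamma)-K_R(\Gamma)|\le C\sum_{|y|\ge R}q^{\Gamma(y)-\Gamma(y_*)}.
$$
\end{lemma}

\begin{proof}
(i) The case $|X|>R$, as well as $X=-R$, is clear. Otherwise the two chains can be coupled so that $m'\in\{m-1,m\}$. Indeed, they agree before $X$, and only $m'$ can move at $X$. After $X$, the chain $m'$ is at least as likely to move as $m$ when $m'=m$, and equally likely when $m'=m-1$.

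(ii) Let $m$ be the chain started far to the left, and $m'$ the chain started at $-R$. Couple them so that $m\le m'$. Both are at most $\Gamma(y_*)$ from the site $y_*$ on. So the expected number of moves of $m$ after $R$ is at most $\sum_{y\ge R}q^{\Gamma(y)-\Gamma(y_*)}$.

At a descent $y$ of $\Gamma$, the conditional mean of $q^{m_y}-q^{m_{y-1}}$ is $(1-q)q^{\Gamma(y)}$, whatever the state of the chain. Hence
$$
\E\bigl[q^{m_R}-q^{m'_R}\bigr]=\E q^{m_{-R}}-q^{\Gamma(-R)}\le\sum_{y\le-R}q^{\Gamma(y)}.
$$
Finally, $q^{m_R}-q^{m'_R}\ge q^{\Gamma(y_*)}(m_R'-m_R)\log(1/q)$.
\end{proof}

\section{Estimates for the homogeneous process}
\label{sec:3}

\subsection{Step initial condition}

In this subsection and the next we use the notation
$$
\tau:=(1-q)t,\qquad n:=\lceil t^{2/3}\rceil,\qquad\omega(y):=\min(y^2/t,\,|y|),\qquad\bar H^x_t(y):=H^x_t(y)-y/2 .
$$
The following one-point estimate is known. It is our only input from exact formulas.

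\begin{theorem}
\label{th:onepoint}
For $\tau\ge1$, $|y|\le0.9\,\tau$ and $A\ge0$,
$$
\Prob\Bigl(\Bigl|\bar H^0_t(y)-\frac\tau4-\frac{y^2}{4\tau}\Bigr|>At^{1/3}\Bigr)\le Ce^{-cA}.
$$
\end{theorem}

For $q=0$ this follows from \cite{Jo} and \cite[Theorem 2]{LR}. It is transferred to $q>0$ by an identity of Borodin and Olshanski \cite[Theorem 10.2]{BO}, in the manner of \cite{ACG}. Let us recall how. Let $\ell=H_t^0(y)-y$ be the number of particles to the right of $y$, and let $f(k)=\prod_{i\ge0}(1+q^{k+i})^{-1}$. The identity states that, for all real $a$,
$$
\E f(\ell-a)=\E\prod_{z\in Z}(1+q^{z-a})^{-1}.
$$
Here $Z$ is a random subset of $\Z_{\ge0}$ whose minimum is distributed as $\ell$ for TASEP at time $\tau$. The last product lies between $f(\min Z-a)$ and $(1+q^{\min Z-a})^{-1}$. So for $k\ge0$ we have $\Prob(\ell\le a)\le C\,\Prob(\min Z\le a+k)+Cq^k$ and $\Prob(\ell\ge a)\le C\,\Prob(\min Z\ge a-k)+Cq^k$. One then takes $k=At^{1/3}/2$.

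In the next two lemmas $t$ is larger than a suitable constant $t_0(q)$. The first lemma follows a standard argument, used for example in \cite{BSS}.

\begin{lemma}
\label{lem:uniform}
With probability at least $1-Ce^{-cA}$,
$$
\bar H^0_t(y)\ge\tau/4+\omega(y)/8-At^{1/3}\qquad\text{for all }y\in\Z .
$$
\end{lemma}

\begin{proof}
We always have $\bar H^0_t(y)\ge|y|/2$, which settles the range $|y|\ge3\tau/4$. Cover the rest by the windows $|y-y_0|\le n$, where $y_0\in n\Z$ and $|y_0|\le0.8\,\tau$.

Suppose that $\bar H^0_t(y)\le\tau/4+y^2/(4\tau)-A't^{1/3}$ for some $y$ in such a window, and take the leftmost such $y$. The height function at time $t$ lies below the step height function with its corner at $y$. So (a) and the Markov property give
$$
\bar H^0_{2t}(2y_0)\le\bar H^0_t(y)+\bar H'(2y_0-y),
$$
where $\bar H'$ is an independent copy of $\bar H_t^0$. By Theorem \ref{th:onepoint}, with conditional probability at least $1/2$ the right-hand side is at most $\tau/2+(2y_0)^2/(8\tau)-(A'-C)t^{1/3}$. By Theorem \ref{th:onepoint} at time $2t$, our supposition therefore has probability at most $Ce^{-cA'}$.

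Take $A'=A+y_0^2/(16\tau t^{1/3})$ and sum over $y_0$. This gives the claim with $A+C$ in place of $A$, which is enough.
\end{proof}

Run all the processes $\zeta^z$ in one graphical construction. Let $X_z$ be the only site at which $\zeta_t^z$ and $\zeta_t^{z-1}$ differ. This is the position of a second class particle. Let $\mathcal G(R)$ be the event that, for some $y_*$ with $|y_*|\le R$,
$$
\bar H^0_t(y)-\bar H^0_t(y_*)\ge\omega(y)/64\qquad\text{for all }|y|\ge R .
$$
The next lemma shows that the probabilities of two rare events multiply. We average over translations, an idea used for geodesics in \cite{BHS}.

\begin{lemma}
\label{lem:second}
For every integer $R\ge2n$ we have $\Prob(\mathcal G(R)^c)\le Ce^{-cR/t^{2/3}}$, and
$$
\Prob(|X_0|\le2R)\le C\frac Rt,\qquad\Prob\bigl(|X_0|\le2R,\ \mathcal G(R)^c\bigr)\le C\frac Rt\,e^{-cR/t^{2/3}}.
$$
\end{lemma}

\begin{proof}
We omit the index $t$. Let $\mathcal A$ be the event that, for $z=0$ and for $z=n$,
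$$
\bar H^z(y)-\bar H^z(0)\ge\omega(y-z)/8-\omega(R)/64\qquad\text{for all }y.
$$
Since $\omega(R)/t^{1/3}\ge R/t^{2/3}$, Lemma \ref{lem:uniform} and Theorem \ref{th:onepoint} give $\Prob(\mathcal A^c)\le Ce^{-cR/t^{2/3}}$.

Let $0\le z\le n$. As $\zeta^0\le\zeta^z\le\zeta^n$, the increment $H^z(y)-H^z(0)$ is at least the same increment of $H^n$ when $y>0$, and at least that of $H^0$ when $y<0$. If $|y-z|\ge R$, then both $\omega(y)$ and $\omega(y-n)$ are at least $\omega(y-z)/4$. So on $\mathcal A$ we have $\bar H^z(y)-\bar H^z(0)\ge\omega(y-z)/64$ for $|y-z|\ge R$. In other words, $\mathcal A$ implies the translate of $\mathcal G(R)$ by $z$, for every $0\le z\le n$. The case $z=0$ gives the first claim.

The number of $z\in\{1,\dots,n\}$ with $-3R<X_z\le3R$ is
$$
\mathcal N=(H^0-H^n)(3R)-(H^0-H^n)(-3R).
$$
If $3R+n\le0.9\,\tau$, Theorem \ref{th:onepoint} gives $\|\mathcal N\|_2\le3nR/\tau+Ct^{1/3}\le CnR/t$. Otherwise the same bound holds because $\mathcal N\le n$. By translation invariance,
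$$
n\,\Prob(|X_0|\le2R)\le\E\mathcal N,\qquad n\,\Prob\bigl(|X_0|\le2R,\ \mathcal G(R)^c\bigr)\le\E[\mathcal N\mathbf 1_{\mathcal A^c}].
$$
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{General initial conditions}

Let $F_t:=P_t\eta(0)$ be the density at the origin at time $t$, viewed as a function of the initial configuration. Write $\bar h(y):=h(y)-h(0)+y/2$.

\begin{proposition}
\label{prop:density}
There is a constant $C_1$ such that the following holds. Let $t\ge1$, let $\eta,\eta'$ satisfy $|\bar h|\le S$ and $|\bar h'|\le S$ on $\Z$, and put $R_0=\lceil C_1(t^{2/3}+\sqrt{St}+S)\rceil$. Then
$$
|F_t(\eta)-F_t(\eta')|\le CR_0/t .
$$
If in addition $\bar h=\bar h'$ on $[-R,R]$ for some integer $R\ge R_0$, then
$$
|F_t(\eta)-F_t(\eta')|\le Ct^{5/3}R^{-3}.
$$
\end{proposition}

\begin{proof}
For $t\le t_0$ the first bound is trivial and the second follows from (b). Let $t>t_0$, and normalize $h(0)=h'(0)=0$. Since $\eta(0)=h(-1)-h(0)$, Proposition \ref{prop:dual} gives
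$$
F_t(\eta)=\E\,\Theta(h),\qquad\Theta(h):=K(h+H^{-1}_t)-K(h+H^0_t).
$$
Here $H^0_t=H^{-1}_t-\mathbf 1_{[X_0,\infty)}$. Let $\Theta_R$ be defined as $\Theta$, with $K_R$ in place of $K$.

Choose $C_1$ so large that $R_0\ge2n$ and $\omega(R_0)\ge128(2S+1)$. For $R\ge R_0$, let $\mathcal R$ be the least number among $R,2R,4R,\dots$ for which $\mathcal G(\mathcal R)$ holds. Each of the four paths $\Gamma$ that appear in $\Theta(h)$ and $\Theta(h')$ satisfies, for $|y|\ge\mathcal R$,
$$
\Gamma(y)-\Gamma(y_*)\ge\omega(y)/64-2S-1\ge\omega(y)/128\ge\sqrt{|y|}/128 .
$$
By Lemma \ref{lem:K}(ii), we may replace $\Theta$ by $\Theta_{\mathcal R}$ at the cost of an error $CR^{-3}$. By Lemma \ref{lem:K}(i), $|\Theta_{\mathcal R}(h)-\Theta_{\mathcal R}(h')|\le\mathbf 1_{|X_0|\le\mathcal R}$. This difference also vanishes if $h=h'$ on $[-\mathcal R,\mathcal R]$. By Lemma \ref{lem:second},
$$
\Prob(|X_0|\le\mathcal R,\ \mathcal R>R)\le\sum_{i\ge0}\Prob\bigl(|X_0|\le2^{i+1}R,\ \mathcal G(2^iR)^c\bigr)\le C\frac Rt\Bigl(\frac{t^{2/3}}R\Bigr)^4 .
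$$
This proves the second bound. For the first, take $R=R_0$ and add $\Prob(|X_0|\le R_0)\le CR_0/t$.
\end{proof}

\subsection{A logarithmic bound}

The next proposition is the main estimate of the paper. The weight $W$ in it may be concentrated on a very rare event, and we assume nothing about it beyond monotonicity.

\begin{proposition}
\label{prop:key}
Let $D\ge1$, and let $W\ge0$ be a bounded measurable function of $\eta$. Assume that either $\nabla_yW\ge0$ for all $|y|\ge D$, or $\nabla_yW\le0$ for all $|y|\ge D$. Then, for $T\ge2$ and $0\le s\le T$,
$$
\Bigl|\int_0^s\av{W\,P_t\theta}\,dt\Bigr|\le C\av W\log T+CT^{-2}\|W\|_\infty .
$$
\end{proposition}

\begin{proof}
\emph{Step 1: the boost identity.} We use Proposition \ref{prop:boost}. The time integral of $P_tL(j_{-1}+j_0)$ is bounded, and so is the contribution of the times $t\le1$. For $t\ge1$ we have
$$
P_tQ\eta(0)=t^{-1}\bigl(P_tB\eta(0)-BF_t\bigr),
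$$
and $B\eta(0)=-j_{-1}$ is bounded. So it suffices to take $s\ge1$ and to bound $\av{W\,BV}$, where $V:=\int_1^sF_t\,dt/t$.

For $l\ge0$, let $\eta^{(l)}$ coincide with $\eta$ on the sites $-2^l<y\le2^l$, and with a fixed alternating configuration $\eta^{(-1)}$ elsewhere. Put
$$
V_l(\eta):=V(\eta^{(l)})-V(\eta^{(l-1)}),\qquad S_l:=\max_{|y|\le2^l}|\bar h(y)|,\qquad\xi_l:=1+2^{-l/2}S_l .
$$
Then $BV=\sum_{l\ge0}BV_l$. In Steps 2 and 3 we fix $l$ and write $N=2^l$.

\emph{Step 2: the size of $V_l$.} We claim that
\begin{equation}
\label{eq:Vl}
|V_l|\le C\xi_lN^{-1/2}.
\end{equation}
Apply Proposition \ref{prop:density} to $\eta^{(l)}$ and $\eta^{(l-1)}$, with $S=S_l+1\le\xi_l\sqrt N$. Let $U_t:=|F_t(\eta^{(l)})-F_t(\eta^{(l-1)})|$, and let $t_*:=\delta N^{3/2}/\xi_l$ for a small constant $\delta$.

The first bound of the proposition and the inequality $U_t\le1$ give $U_t\le C(t^{-1/3}+\sqrt{S/t})$. So the times $t\ge t_*$ contribute at most $C(t_*^{-1/3}+\sqrt{S/t_*})\le C\xi_lN^{-1/2}$ to $|V_l|$.

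Now let $1\le t\le t_*$, so that $t^{2/3}\le\delta^{2/3}N$ and $\sqrt{St}\le\sqrt\delta N$. If $S\le\sqrt\delta N$, then $R_0\le N/2$. The second bound of the proposition gives $U_t\le Ct^{5/3}N^{-3}$, and these times contribute at most $CN^{-1/2}$. If $S>\sqrt\delta N$, then $t_*\le\sqrt\delta N$, and (b) gives $U_t\le Ce^{-N/2}$. This proves \eqref{eq:Vl}.

\emph{Step 3: summation by parts.} We claim that
\begin{equation}
\label{eq:scale}
|\av{W\,BV_l}|\le C\av{W\xi_{l+1}^2}.
\end{equation}
We have $L_yV_l=0$ for $|y|>N$. By \eqref{eq:Vl}, the bonds with $|y|<D$ contribute at most $C\av{W\xi_l}$. We treat the bonds $y\ge D$; the bonds $y\le-D$ are treated in the same way.

Let $\chi(y):=\max(\min(y,2N-y),0)$ for $y\ge D$, and $\chi(y):=0$ otherwise. The quantity to be bounded is $\sum_y\chi(y)\av{WL_yV_l}$. For every bounded $f$,
\begin{equation}
\label{eq:ibp}
\sum_y\chi(y)\av{\nabla_yf}=-4\av{Mf},\qquad M:=\sum_y\chi(y)\bigl(\eta(y)-\eta(y+1)\bigr).
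\end{equation}
Since $M=\sum_y(\chi(y)-\chi(y-1))(\bar h(y-1)-\bar h(y))$, we have $|M|\le C\sqrt N\xi_{l+1}$. Expanding both sides, one checks that
\begin{align*}
4\av{WL_yV_l}&=\av{(W^{10}-qW^{01})\nabla_yV_l}\\
&=(1-q)\av{\nabla_y(WV_l)}-\av{(V_l^{01}-qV_l^{10})\nabla_yW}.
\end{align*}
By \eqref{eq:ibp} and \eqref{eq:Vl}, the first term contributes at most $C\av{W\xi_{l+1}^2}$.

For the second term we replace $\xi_l$ by the smoother function
$$
\psi:=1+N^{-1/2}\log\sum_{|y|\le N}2\cosh\bar h(y),\qquad\xi_l\le\psi\le C\xi_l .
$$
A jump across a bond $y\ne0$ changes only the term with index $y$ in this sum, and by a factor of at most $e$. Hence $\psi^{10}\le2\psi^{01}$ and
$$
\sum_{y\ne0}\eta(y)(1-\eta(y+1))\,|\nabla_y\psi|\le CN^{-1/2}.
$$
By \eqref{eq:Vl}, $|V_l^{01}-qV_l^{10}|\le CN^{-1/2}\psi^{01}$. We also have $\psi^{01}\nabla_yW=\nabla_y(\psi W)-W^{10}\nabla_y\psi$. The sign of $\nabla_yW$ is constant on the support of $\chi$, and $\chi\le N$. So \eqref{eq:ibp} gives
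\begin{align*}
\sum_y\chi(y)\av{\psi^{01}|\nabla_yW|}
&\le4\av{|M|\psi W}+4N\Bigl\langle W\sum_{y\ne0}\eta(y)(1-\eta(y+1))|\nabla_y\psi|\Bigr\rangle\\
&\le C\sqrt N\av{W\xi_{l+1}^2}.
\end{align*}
This proves \eqref{eq:scale}.

\emph{Step 4: the sum over scales.} Let $k$ be the least integer with $2^k\ge4C_0T$. By (b), $\sum_{l>k}|BV_l|\le CT^{-2}$.

Let $Z_0=S_0$. For $i\ge1$, let $Z_i$ be $2^{-i/2}$ times the largest oscillation of $\bar h$ on the two intervals $\pm[2^{i-1},2^i]$. Under $\nu$ these variables are independent and satisfy $\av{e^{cZ_i^2}}\le2$. Since $\xi_l\le1+\sum_{i\le l}2^{(i-l)/2}Z_i$, we have
$$
\sum_{l\le k+1}\xi_l^2\le Ck+C\sum_{i\le k+1}Z_i^2 .
$$
By the exponential Markov inequality, the left-hand side is at most $Ck$, with a larger $C$, outside an event of probability $16^{-k}$. It never exceeds $C2^k$. So the sum of \eqref{eq:scale} over $l\le k$ is at most $Ck\av W+C8^{-k}\|W\|_\infty$.
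\end{proof}

\section{Application to the slow bond problem}
\label{sec:4}

Consider the ASEP with rates $r$, started with particles at all sites $\le0$ and holes elsewhere. By (a), this initial condition maximizes the current through the bond $0$, and the expected current is subadditive in time. So the \emph{maximal current}
$$
J(r):=\lim_{t\to\infty}\frac{\E[h_t(0)-h_0(0)]}{t}
$$
exists. For $r\equiv1$ it equals $J_0:=(1-q)/4$. A \emph{slow bond} is the case $r_0=1-\varepsilon$ and $r_y=1$ for $y\ne0$. For $q=0$ the following is known; the lower bound is from \cite{BSS} and the upper bound is from \cite{SSZ}.

\begin{theorem}
For TASEP with a slow bond and for every $k\ge1$, there is a constant $C_k$ such that $0<1/4-J(r)\le C_k\varepsilon^k$ for all $\varepsilon\in(0,1)$.
\end{theorem}

We now state our main result.

\begin{theorem}
\label{th:main}
Fix $q\in(0,1)$ and an integer $d\ge0$. There are $c,C,\varepsilon_0>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$. Assume that $|r_y-1|\le\varepsilon$ for $|y|\le d$, and that $r_y=1$ for $|y|>d$. Then
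$$
J(r)\ \ge\ \frac{1-q}4-e^{-c/\varepsilon}.
$$
Moreover, for the process started from $\nu$ and for all $t\ge3$,
$$
\Bigl|\frac{\E[h_t(0)-h_0(0)]}t-\frac{1-q}4\Bigr|\le C\varepsilon\,t^{-1/3}\log t+e^{-c/\varepsilon}.
$$
\end{theorem}

\begin{remark}
The inequality $J(r)\le J_0$ is standard, because away from the defect the process is homogeneous. So for a slow bond $J(r)$ agrees with $J_0$ to all orders in $\varepsilon$. The assumption $q>0$ enters through the factor $q$ in Corollary \ref{cor:source}.
\end{remark}

\begin{proof}
The step initial condition maximizes the current, so the first statement follows from the second. Fix $t\ge3$, write $r_y=1-\varepsilon_y$, and set
$$
\Phi:=\frac1t\int_0^tP^r_vh(0)\,dv,\qquad\Psi:=\frac{P^r_th(0)-h(0)}t,\qquad\kappa:=\sum_{|y|\le d}\av{\nabla_y\Phi}.
$$
The function $\Psi$ depends on $\eta$ only, and $\av\Psi$ is the mean current that we need to estimate. Since $L^r\Phi=\Psi$, we have
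\begin{equation}
\label{eq:poisson}
L\Phi=\Psi+\sum_{|y|\le d}\varepsilon_y\,j_y\nabla_y\Phi .
\end{equation}
By (c), $\av{L\Phi}=\av{j_0}=J_0$. Also $\nabla_y\Phi\ge0$ and $|j_y|\le1$. Therefore
\begin{equation}
\label{eq:loss}
|\av\Psi-J_0|\le\varepsilon\kappa .
\end{equation}

Let $T\ge2$ and $|x|\le d$, and define
$$
\sigma:=\sigma_x+\sigma_{x+1},\qquad u_x(s):=\av{\sigma P_s\Phi},\qquad G_s:=\int_0^sP_v^*\sigma\,dv .
$$
Corollary \ref{cor:source} gives
\begin{equation}
\label{eq:lower}
c\kappa\le\sum_{|x|\le d}u_x(0).
\end{equation}
By reflection and translation, Proposition \ref{prop:key} with $D=2d+5$ shows that, for $s\le T$,
\begin{equation}
\label{eq:G}
|\av{WG_s}|\le C\av W\log T+CT^{-2}\|W\|_\infty
\end{equation}
whenever $W\ge0$ is bounded and $\nabla_zW$ has one sign for all $|z|\ge d+2$. We will apply this twice.

\emph{Step 1: $u_x$ changes slowly.} By \eqref{eq:poisson},
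$$
u_x(s)-u_x(0)=\int_0^s\av{\sigma P_v\Psi}\,dv+\sum_{|y|\le d}\varepsilon_y\av{G_s\,j_y\nabla_y\Phi}.
$$
By (a), all the differences $\nabla_z$ of $P_vP^r_th(0)$ and of $P_vh(0)$ lie in $[0,1]$. So \eqref{eq:pairing} gives $|\av{\sigma P_v\Psi}|\le C/t$.

Next, $j_y\nabla_y\Phi=W_1-qW_2$, where $W_1$ and $W_2$ are $\nabla_y\Phi$ multiplied by the indicators that the bond $y$ carries $10$ and $01$, respectively. By Theorem \ref{th:pos}, $0\le W_i\le1$ and $\nabla_zW_i\ge0$ for $|z-y|\ge2$. So \eqref{eq:G} applies, and
\begin{equation}
\label{eq:slow}
|u_x(s)-u_x(0)|\le CT/t+C\varepsilon\kappa\log T+CT^{-2}\qquad\text{for }0\le s\le T.
\end{equation}

\emph{Step 2: $u_x$ is small on average.} We claim that
\begin{equation}
\label{eq:small}
\Bigl|\int_0^Tu_x(s)\,ds\Bigr|\le C\sqrt T\log T .
\end{equation}
Let $R=\lceil C_0T\rceil+d+5$. Write $\Phi=h(R)+\varphi_1-\varphi_2$, where $\varphi_1=\Phi-h(0)$ and $\varphi_2=h(R)-h(0)$. By \eqref{eq:pairing} and (b), $|\av{\sigma P_sh(R)}|\le Ce^{-T}$ for $s\le T$. So it suffices to bound $\av{G_T\varphi}$ for $\varphi=\varphi_1$ and $\varphi=\varphi_2$.

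By (a), the function $\varphi$ is non-decreasing in $h-h(0)$, and changing one site changes it by at most one. Let $\tilde\varphi$ be the conditional expectation of $\varphi-\av\varphi$ given the sites $|y|\le R$. Then
$$
|\tilde\varphi|\le2R+1,\qquad\av{\tilde\varphi^2}\le2R+1,\qquad\nabla_z\tilde\varphi\ge0\quad\text{for }z\ne0 .
$$
We have $\av{G_T}=0$. By (b), changing a site $y$ with $|y|>R$ changes $G_T$ by at most $CTe^{-|y|}$. Revealing these sites one at a time, we obtain $|\av{G_T\varphi}-\av{G_T\tilde\varphi}|\le C$. Now apply \eqref{eq:G} to the positive and negative parts of $\tilde\varphi$. This gives $|\av{G_T\tilde\varphi}|\le C\sqrt T\log T$ and proves \eqref{eq:small}.

\emph{Step 3: conclusion.} Average \eqref{eq:slow} over $s\in[0,T]$, and use \eqref{eq:small} and \eqref{eq:lower}. We get
$$
\kappa\le C_2\bigl(T^{-1/2}\log T+T/t\bigr)+C_2\,\varepsilon\kappa\log T ,
$$
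where $C_2$ depends only on $q$ and $d$. Choose $T=\min\bigl(t^{2/3},e^{1/(2C_2\varepsilon)}\bigr)$, which is at least $2$ if $\varepsilon_0$ is small. The last term is then at most $\kappa/2$, and so
$$
\kappa\le Ct^{-1/3}\log t+Ce^{-1/(6C_2\varepsilon)}.
$$
Together with \eqref{eq:loss}, this proves the theorem.
\end{proof}

\end{document}
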